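\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\BB}{\overline{B}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}

\newtheorem*{vanishing}{Vanishing theorem}
\newtheorem*{herman}{Herman's theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A vanishing theorem for flow cycles]
{A vanishing theorem for flow cycles\\ in diffeomorphism groups}
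\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flow of a compactly supported smooth vector field on a manifold $M$ is a homomorphism of discrete groups $\R\to\Diff_c(M)$. Tsuboi proved that it is trivial in homology when $M$ is the line, and asked whether this holds for other manifolds. We prove that it does for every $M$ of dimension at least two, in all positive degrees and with integer coefficients. No assumption is made on the zeros or the dynamics of the vector field. More strongly, the foliations obtained by suspending the flow along closed $1$--forms are concordant to product foliations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we answer a question of Tsuboi on the homology of diffeomorphism groups. Let $M$ be a smooth manifold without boundary, and let $\Diff_c(M)$ be its group of compactly supported $C^\infty$ diffeomorphisms. A superscript $\delta$ indicates the discrete topology. Let $\varphi^t=\exp(tX)$ be the flow of a compactly supported vector field $X$. For real numbers $t_1,\dots,t_k$, the commuting diffeomorphisms $\varphi^{t_1},\dots,\varphi^{t_k}$ define a flat $M$--bundle over the torus $T^k$, and hence a $k$--cycle of $\Diff_c(M)^\delta$. These \textit{flow cycles} generate the image of
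\[
\varphi_*\colon H_k(\R^\delta;\Z)=\textstyle\bigwedge^k_\Q\R\longrightarrow H_k(\Diff_c(M)^\delta;\Z),\qquad k\ge1 .
\]
Tsuboi proved that they bound for $k=2$ on the circle \cite{T1}, and for all $k$ on the line \cite{T3}. In \cite{T3} he asked whether they bound on every manifold.\footnote{Our account of \cite{T3} follows a passage in the arXiv source file of \cite{N}. No result of \cite{T3} is used below.}

The flow in fact gives a map from $B\R^\delta$ to the classifying space $\BB\Diff_c(M)$ for \textit{foliated products}, which in turn maps to $B\Diff_c(M)^\delta$. A closed $1$--form $\theta$ on a manifold $N$ determines a foliated product $\F(\theta,X)$ on $N\times M$ (see Section \ref{sec2}). Our main result is Theorem \ref{main}, which reads as follows. The superscript $+$ denotes Quillen's plus construction.

\begin{vanishing}
Let $\dim M\ge2$, and let $X$ be any compactly supported smooth vector field on $M$.
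\begin{enumerate}
\item For every closed $1$--form $\theta$ on a closed manifold $N$, the Haefliger structure $\F(\theta,X)$ is concordant to the product structure on $N\times M$.
\item The map $B\R^\delta\to\BB\Diff_c(M)^+$ is null-homotopic on every finite subcomplex.
\item For all $k\ge1$, the homomorphisms from $H_k(\R^\delta;\Z)$ to $H_k(\BB\Diff_c(M);\Z)$ and to $H_k(\Diff_c(M)^\delta;\Z)$ are zero.
\end{enumerate}
\end{vanishing}

For $k=1$, statement (3) follows from Thurston's perfectness theorem \cite{Th1}. The Haefliger--Thurston conjecture predicts that $H_k(\BB\Diff_c(M);\Z)=0$ for $1\le k\le\dim M$, so it would give (3) in that range only. Nariman \cite{N} discusses this conjecture and proves vanishing results in low degrees for a Lie group acting on itself. Tsuboi \cite{T2}, \cite{T4} has general vanishing theorems when the differentiability is low compared with the dimension, and in class $C^1$. Our null-homologies are of class $C^\infty$, and the degree is unrestricted.

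The proof is a version of Mather's infinite repetition argument \cite{M1}, and it is outlined in Section \ref{sec2}. Section \ref{sec3} reviews the homotopy theory which we need. In Section \ref{sec4} we introduce groups of \textit{rapid families} of diffeomorphisms and prove that their universal covers are perfect. This is a quantitative statement about commutators of diffeomorphisms near the identity. The use of such commutators to kill cycles carried by $2$--tori goes back to Tsuboi \cite{T1}, and our proof of perfectness adapts that of Haller--Rybicki--Teichmann \cite{HRT}.

The new step is an induction on the degree, carried out in Sections \ref{sec5} and \ref{sec6}. We repeat a cycle along the orbits of a flow which is very slow in one direction and contracts a second direction. Each copy then becomes thin enough for the whole construction to be repeated in its neighborhood, with the two directions exchanged if necessary. In Section \ref{sec7} we pass from Euclidean space to arbitrary manifolds. Section \ref{sec8} gives the consequences for concordance and cobordism of foliations.

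\section{Flow cycles and changes of basis}
\label{sec2}

Let $\theta$ be a closed $1$--form on $N$. The vectors $(\xi,\theta(\xi)X)$, $\xi\in TN$, are tangent to a foliation $\F(\theta,X)$ of $N\times M$ transverse to the fibers $M$. Its holonomy along a loop $\gamma$ is $\varphi^t$ with $t=\int_\gamma\theta$. The flow cycles correspond to $N=T^k$ and the linear form $\theta$ with period vector $t=(t_1,\dots,t_k)$.

The class $t_1\wedge\dots\wedge t_k\in\bigwedge^k_\Q\R$ is unchanged by the action of $\SL_k(\Q)$ on $t$. This allows us to shorten the period vector at a definite rate.

\begin{lemma}\label{halve}
For $k\ge2$ there is a finite set $\mathcal A\subset\SL_k(\Q)$ such that for every $t\in\R^k$ some $A\in\mathcal A$ satisfies $|At|\le|t|/2$.
\end{lemma}

\begin{proof}
The group $\SL_k(\Q)$ is dense in $\SL_k(\R)$, which acts transitively on $\R^k\setminus\{0\}$. So the open sets $\{t:|At|<1/2\}$, $A\in\SL_k(\Q)$, cover the unit sphere. Take a finite subcover.
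\end{proof}

Here is an outline of how the lemma will be used. Put $u_0=t$ and $u_{n+1}=A_nu_n$, with $A_n\in\mathcal A$ and $|u_n|\le2^{-n}|t|$. Suppose that a diffeomorphism $\tau$ moves the support of $X$ through a sequence of disjoint sets, and place the flow cycle with periods $u_n$ on the $n$--th set. The infinite product is smooth if $\tau$ contracts slowly enough. Conjugation by $\tau$ shows that deleting its first factor has the same effect as replacing each $u_n$ by $A_nu_n$. One would like to conclude that the first factor is null-homologous.

For this, one has to split the product into finitely many parts according to the value of $A_n$, and change the basis in each part separately. These parts are interlaced and accumulate on a common set. The splitting therefore produces cross terms, which are products of cycles of lower degree. To remove them, we need null-homologies for infinitely many cycles at once, and these must tend rapidly to the identity. For this reason the whole argument will be carried out for families.

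\section{Review of classifying spaces for foliated products}
\label{sec3}

\subsection{The Mather--Thurston theorem}

Our groups $H$ are directed unions of topological groups $H_K$. For $\Diff_c(M)$ the index $K$ is a compact set containing the supports, and a real vector space is the union of its finite dimensional subspaces. Paths and singular simplices are required to lie in some $H_K$. A homomorphism $H\to H'$ is called continuous if it maps each $H_K$ continuously to some $H'_{K'}$.

Let $\BB H$ be the realization of the singular complex of $H$, divided by the right action of $H^\delta$. The following properties are standard.
\begin{enumerate}
\item $\BB$ is a functor and preserves finite products.
\item $\pi_1\BB H$ is the group $\widetilde H$ of homotopy classes of paths starting at the identity.
\item Conjugation by an element of the identity path component induces a map homotopic to the identity of $\BB H$.
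\item There is a natural map $\BB H\to BH^\delta$. It is a homotopy equivalence if $H$ is a vector space.
\end{enumerate}
If $\widetilde H$ is perfect, we write $Z(H)=(\BB H)^+$. This is a simply connected space with the homology of $\BB H$. Up to homotopy, $Z$ is again a functor which preserves finite products.

Let $M$ have dimension $q$, and let $N$ be closed. By a \textit{structure} on $N\times M$ we mean a Haefliger structure \cite{Ha} of codimension $q$, together with an isomorphism of its normal bundle with the pull-back of $TM$. Outside a compact set it is required to be the \textit{product structure}, given by the projection to $M$. A \textit{concordance} is such a structure on $(N\times[0,1])\times M$. A foliated product over $N$ with compact support defines both a structure and a classifying map $N\to\BB\Diff_c(M)$.

\begin{theorem}[Mather, Thurston \cite{M2}, \cite{Th1}]\label{MT}
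Let $M$ be closed or the interior of a compact manifold.
\begin{enumerate}
\item The group $\widetilde{\Diff}_c(M)$ is perfect.
\item Two foliated products over $N$ have homotopic classifying maps to $Z(\Diff_c(M))$ if and only if their structures are concordant.
\end{enumerate}
\end{theorem}

The usual statement is that $\BB\Diff_c(M)$ maps by a homology isomorphism to the space of compactly supported lifts of the tangent map of $M$ to $B\Gamma_q$, and that the fiber $\BB\Gamma_q$ is $(q+1)$--connected. The space of lifts is therefore simply connected, so it is a model for $Z(\Diff_c(M))$. Homotopy classes of maps from $N$ to this space are concordance classes of structures.

\subsection{Maps defined on tori}

Let $V$ be a real vector space, and let $e\colon V\to H$ be a continuous homomorphism, with $\widetilde H$ perfect. A $k$--tuple $v\in V^k$ defines a homomorphism $\Z^k\to V$, and hence a map
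\[
e_v\colon T^k=B\Z^k\longrightarrow BV^\delta\simeq\BB V\longrightarrow Z(H).
\]
Its homotopy class depends only on the homomorphism $\R^k\to H$, $\xi\mapsto e(\sum\xi_jv_j)$. We call $e$ \textit{$k$--trivial} if $e_v$ is null-homotopic for all $v\in V^k$. This implies $j$--triviality for $j\le k$. Since $Z(H)$ is simply connected, $e$ is always $1$--trivial.

Let $c\colon T^k\to S^k$ be the map collapsing the $(k-1)$--skeleton of the product cell structure.

\begin{lemma}\label{torus}
Let $k\ge2$, and suppose that $e$ is $(k-1)$--trivial.
\begin{enumerate}
\item For each $v\in V^k$ there is a unique $o(v)\in\pi_kZ(H)$ with $e_v\simeq o(v)\circ c$.
\item We have $o(Av)=o(v)$ for all $A\in\SL_k(\Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=Z(H)$. Let $L\subset L'$ be subcomplexes of $T^k$ which differ by one $j$--cell, $j\ge1$. The attaching map of a cell of a torus becomes null-homotopic after one suspension. So the first map in the Puppe sequence
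\[
[\Sigma L,Z]\to\pi_jZ\to[L',Z]\to[L,Z]
\]
is zero. Hence $\pi_jZ$ maps bijectively onto the set of classes in $[L',Z]$ which are trivial on $L$.

Suppose that $e_v|L$ is null-homotopic and that $j<k$. Then $e_v|L'$ comes from an element of $\pi_jZ$. The closure of the new cell is a coordinate torus $T^j$, on which $e_v$ is null-homotopic by hypothesis. By the injectivity just proved, applied to $T^j$, our element is zero. Thus $e_v$ is null-homotopic on the $(k-1)$--skeleton, by induction over the cells. The case $j=k$ of the bijection now gives (1).

For an integer matrix $B$, the map $e_{Bv}$ is the composite of $e_v$ with a self-map of $T^k$ of degree $\det B$. Maps $T^k\to S^k$ are classified by their degree, so $o(Bv)=(\det B)\,o(v)$. If $A=B/d$ has determinant one, with $d$ a positive integer, then
\[
o(Av)=o(B(v/d))=d^k\,o(v/d)=o(v).\qedhere
\]
\end{proof}

\section{Rapid families of diffeomorphisms}
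\label{sec4}

From now on $q\ge2$ and $D=(-4,4)^q$. We write $|\cdot|_r$ for the $C^r$ norm.

\begin{definition}
A \textit{weighted set} is a set $I$ with a function $w\colon I\to[1,\infty)$ such that $\{i:w_i\le C\}$ is finite for every $C$. For families of numbers indexed by $I$, with $\varepsilon_i>0$, we write $a=O(\varepsilon^\infty)$ if $\sup_i|a_i|\,\varepsilon_i^{-m}<\infty$ for every $m\ge0$. A family is \textit{rapid} if it is $O((1/w)^\infty)$.
\end{definition}

The phrase `almost all $i$' means all but finitely many. We shall twice need to insert an intermediate scale.

\begin{lemma}\label{scale}
Given rapid families $a^{(1)},a^{(2)},\dots$, there is a rapid family $\varepsilon$, with $0<\varepsilon_i\le1$, such that $a^{(r)}=O(\varepsilon^\infty)$ for every $r$.
\end{lemma}

\begin{proof}
Let $m_i$ be the largest integer $m\in[1,w_i]$ such that $|a_i^{(r)}|\le w_i^{-m^2}$ for all $r\le m$. Put $m_i=1$ if there is none. Each fixed $m$ satisfies this condition for almost all $i$, so $m_i\to\infty$. Take $\varepsilon_i=w_i^{-m_i}$.
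\end{proof}

\begin{definition}
For a compact set $K\subset D$, let $G_K(I)$ consist of the families $f=(f_i)_{i\in I}$ of diffeomorphisms of $\R^q$ supported in $K$, such that $|f_i-\id|_r$ is rapid for every $r$. Give it the topology defined by the distances $\sup_iw_i^m|f_i-g_i|_r$, for $m,r\ge0$. Put $G(I)=\bigcup_KG_K(I)$.
\end{definition}

By the chain rule, $G_K(I)$ is a topological group under termwise composition. If $I$ is a point, then $G(I)=\Diff_c(D)$. For a finite partition $I=I_1\sqcup\dots\sqcup I_l$ we have
\begin{equation}\label{product}
G(I)=G(I_1)\times\dots\times G(I_l).
\end{equation}

\begin{theorem}\label{perfect}
For every weighted set $I$, the group $\widetilde G(I)$ is perfect.
\end{theorem}

We use the following result of Herman \cite{He} (cf.\ \cite{HRT}, Section 2). Here $R_\mu$ is the rotation of $S^1=\R/\Z$ by $\mu$.

\begin{herman}
There are an irrational number $\alpha$, a neighborhood $U$ of $R_\alpha$ in $\Diff(S^1)$, and smooth maps $\kappa\colon U\to\R$ and $h\colon U\to\Diff_+(S^1)$, such that $\kappa(R_\alpha)=0$, $h(R_\alpha)=\id$ and
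\[
g=R_{\kappa(g)}\,h(g)\,R_\alpha\,h(g)^{-1},\qquad g\in U .
\]
\end{herman}

Composing $h(g)$ on the right with a rotation, we may assume that it fixes $0$. A diffeomorphism commuting with $R_\alpha$ is a rotation. Comparing rotation numbers, we therefore find $\mu_0>0$ such that
\begin{equation}\label{rotations}
\kappa(R_{\alpha+\mu})=\mu,\qquad h(R_{\alpha+\mu})=\id\qquad\text{for }|\mu|\le\mu_0 .
\end{equation}

Herman's theorem produces commutators with one fixed entry $R_\alpha$, whereas we need both entries to be rapid. We achieve this by applying the theorem to a high power.

\begin{lemma}\label{commutators}
Let $f\in G(I)$. After finitely many indices are omitted, $f$ is a product of $4q$ commutators in $G(I)$.
\end{lemma}

\begin{proof}
We omit finitely many indices whenever a rapid quantity needs to be small. Let the $f_i$ be supported in a closed cube $K\subset D$.

\smallskip\noindent\textit{Step 1: Reduction to circles.}
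Let $g_i^j$ be the map whose first $j$ components are those of $f_i$ and whose other components are those of the identity. Then $g^j\in G_K(I)$, and $f$ is the product of the $q$ families $g^j(g^{j-1})^{-1}$. The $j$--th of these moves only the $j$--th coordinate. It suffices to write a family $f$ of this kind as a product of four commutators.

Since $q\ge2$, the segments of $K$ parallel to the $j$--th axis can be closed up to circles in $D$. This gives an open subset of $D$ containing $K$ and diffeomorphic to $P\times S^1$, with $P$ an open cube in $\R^{q-1}$. In these coordinates $f_i$ is a smooth family $f_{i,p}\in\Diff(S^1)$, equal to the identity for $p$ outside a fixed compact set $P_0\subset P$. Choose $\chi\in C_c^\infty(P)$ with $\chi=1$ on $P_0$.

\smallskip\noindent\textit{Step 2: Reduction to rotations.}
By Lemma \ref{scale}, there are positive integers $d_i$ such that $1/d$ is rapid and $|f_i-\id|_r=O((1/d)^\infty)$ for all $r$. In this proof, a family of functions is called \textit{negligible} if each of its $C^r$ norms, in all variables, is $O((1/d)^\infty)$. For $|\mu|\le\mu_0$ put $R=R_{(\alpha+\mu)/d_i}$ and
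\[
F_i(\mu,p)=(Rf_{i,p})^{d_i}=\Big(\prod_{l=1}^{d_i}R^lf_{i,p}R^{-l}\Big)R_{\alpha+\mu}.
\]
As a function of $\mu$, $p$ and the point of $S^1$, each factor in the product is within $C_r|f_i-\id|_r$ of the identity in $C^r$, because $l/d_i\le1$. For $r\ge1$, a composite of $d$ maps within $\epsilon$ of the identity in $C^r$ is within $C_rd\epsilon$ of the identity, provided that $d\epsilon$ is small. Hence $F_i(\mu,p)-R_{\alpha+\mu}$ is negligible.

Composition with $\kappa$ and $h$ defines smooth maps on the Fr\'echet manifolds of families parametrized by $(\mu,p)$ in a compact cube. Such maps are locally Lipschitz for each seminorm of the target. So by \eqref{rotations}, the families $\kappa(F_i(\mu,p))-\mu$ and $h(F_i(\mu,p))-\id$ are negligible. By the implicit function theorem, the equation $\kappa(F_i(\mu,p))=0$ has a unique solution $\mu=\mu_i(p)$, which is smooth and negligible. Put $h_{i,p}=h(F_i(\mu_i(p),p))$. Then $h_i-\id$ is negligible. Outside $P_0$ we have $\mu_i=0$ and $h_i=\id$.

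For $\mu=\mu_i(p)$, the $d_i$--th power of $h_{i,p}^{-1}Rf_{i,p}h_{i,p}$ is $R_\alpha$. So this diffeomorphism commutes with $R_\alpha$, and it is a rotation by $(\alpha+l)/d_i$ for some integer $l$. The residue of $l$ modulo $d_i$ is locally constant in $p$ and vanishes outside $P_0$, so it vanishes everywhere. With the convention $[a,b]=aba^{-1}b^{-1}$, we get
\[
f_{i,p}=R_{-\mu_i(p)/d_i}\circ\big[R_{-\alpha\chi(p)/d_i},\,h_{i,p}\big].
\]
Both entries of this commutator define elements of $G(I)$.

\smallskip\noindent\textit{Step 3: Rotations.}
Regard the rotations as elements of $\mathrm{PSL}_2(\R)\subset\Diff(S^1)$. Choose a basis $Y_1,Y_2,Y_3$ of $\mathfrak{sl}_2(\R)$ consisting of nilpotent elements, and choose $Y_l'$ with $[Y_l',Y_l]=Y_l$. For small $\nu$ we have $R_\nu=\prod_{l=1}^3\exp(c_l(\nu)Y_l)$, with $c_l$ smooth and $c_l(0)=0$. Take $\nu=-\mu_i(p)/d_i$. Then
\[
\exp(c_l(\nu)Y_l)=\Big[\exp\Big(\frac{\chi(p)}{d_i}Y_l'\Big),\ \exp\Big(\frac{c_l(\nu)}{e^{1/d_i}-1}Y_l\Big)\Big].
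\]
Since $1/d$ is rapid and $\nu$ is negligible, both entries again lie in $G(I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perfect}]
Let $f^t$, $0\le t\le1$, be a path in $G(I)$ starting at the identity. By compactness, $\sup_t|f_i^t-\id|_1\le C/w_i$. By Lemma \ref{commutators} we have $f^1=\prod_l[g_l,h_l]$ on the complement $I_1$ of a finite set $I_0$.

Join the identity to $g_l$ and $h_l$ by straight line paths $g_l^t$ and $h_l^t$. After enlarging $I_0$, these are paths in $G(I_1)$, and both $f^t$ and $\prod_l[g_l^t,h_l^t]$ consist of families whose derivatives are everywhere within $1/2$ of the identity matrix in operator norm. Such families form a convex subset of $G(I_1)$. So the two paths are homotopic with fixed endpoints, and the $I_1$--component of $f^t$ is a product of commutators in $\widetilde G(I_1)$. The same holds for the $I_0$--component by Theorem \ref{MT}(1).
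\end{proof}

\section{Assembly along a contracting flow}
\label{sec5}

Write the points of $\R^q$ as $(x,y,z)\in\R\times\R\times\R^{q-2}$, and put
\[
\sigma_{a,b}(x,y,z)=(ax,by,z),\qquad Q=[-1,1]^q .
\]
Let $I$ be a weighted set, and let $\varepsilon$ be a rapid family with $0<\varepsilon_i\le1/8$. We make $J=I\times\{0,1,2,\dots\}$ into a weighted set with weight $w'$, and define numbers $s_{i,n}$ and $\lambda_{i,n}$, by
\begin{equation}\label{J}
w'_{i,n}=\frac{1+n}{\varepsilon_i},\qquad s_{i,n}=100\,n\,\varepsilon_i,\qquad
\lambda_{i,n}=\exp\big(2-\sqrt{4+2s_{i,n}}\,\big).
\end{equation}
Since $2s_{i,n}\le25n$, we have
\begin{equation}\label{bounds}
w'_{i,n}\le\frac{1+s_{i,n}}{\varepsilon_i^2},\qquad
e^{-5\sqrt n}\le\lambda_{i,n}\le1,\qquad
\lambda_{i,n}\le C_m(1+s_{i,n})^{-m}
\end{equation}
for every $m$. Thus $\lambda$ decays faster than any power of $s$, but more slowly than any exponential in $n$.

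\begin{proposition}\label{assembly}
There are a continuous homomorphism $\Psi\colon G(J)\to G(I)$ and an element $\tau$ of the identity path component of $G(I)$ with the following properties.
\begin{enumerate}
\item For each $i$, the sets $\tau_i^n(\sigma_{1,\varepsilon_i}Q)$, $n\ge0$, are pairwise disjoint.
\item Put $L_{i,n}=\sigma_{1/\lambda_{i,n},\,\varepsilon_i}$. Let $g\in G(J)$, and suppose that each $\gamma_{i,n}=L_{i,n}\,g_{i,n}\,L_{i,n}^{-1}$ is supported in $\sigma_{1,\varepsilon_i}Q$. Then
\[
\Psi(g)_i=\prod_{n\ge0}\tau_i^n\,\gamma_{i,n}\,\tau_i^{-n}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=1+y$ and consider the vector field $W=-\eta x\,\partial_x-\eta^3\partial_y$. On the half space $\eta>0$, its flow $\Phi^s$, $s\ge0$, fixes $z$ and is given by
\begin{equation}\label{flow}
\eta(s)=(\eta^{-2}+2s)^{-1/2},\qquad x(s)=x\exp\big(\eta^{-1}-\sqrt{\eta^{-2}+2s}\,\big).
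\end{equation}
In particular, $\Phi^s$ increases the function $\eta^{-2}/2$ by $s$. On the slab $S_i=\{|y|\le4\varepsilon_i\}$ we have $1/2\le\eta\le3/2$, so this function varies there by at most $64\varepsilon_i$. Hence for fixed $i$ the slabs $\Phi^{s_{i,n}}(S_i)$ are pairwise disjoint.

Multiply $W$ by a function with compact support in $D$ and equal to $1$ on $[-2,2]^q$. Let $\tau_i$ be the time $100\varepsilon_i$ map of the resulting field. Since $\varepsilon$ is rapid, $\tau=(\tau_i)$ lies in the identity path component of $G(I)$. By \eqref{flow}, forward orbits starting in $\sigma_{1,\varepsilon_i}Q$ stay in $Q$. So $\tau_i^n=\Phi^{s_{i,n}}$ on $\sigma_{1,\varepsilon_i}Q$, which proves (1).

Next define embeddings
\[
\psi_{i,n}=\Phi^{s_{i,n}}\circ L_{i,n}\colon D\longrightarrow\Phi^{s_{i,n}}(S_i).
\]
With $s=s_{i,n}$, and now with $\eta=1+\varepsilon_iy$, we have
\[
\psi_{i,n}(x,y,z)=\big(xE(\eta,s),\ (\eta^{-2}+2s)^{-1/2}-1,\ z\big),
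\]
where
\[
E(\eta,s)=\exp\big(\rho(1/\eta)-\rho(2)\big),\qquad\rho(p)=p-\sqrt{p^2+2s}.
\]
Since $0\le\rho'\le1$ and $2/3\le1/\eta\le2$, we have $e^{-2}\le E\le1$. So all the $\psi_{i,n}$ map a given compact subset of $D$ into one compact subset of $D$.

For $1/2\le\eta\le3/2$, the $\eta$--derivatives of $E$, of $1/E$ and of $\eta'=(\eta^{-2}+2s)^{-1/2}$ are bounded uniformly in $s\ge0$. So the derivatives of $\psi_{i,n}$ of each order are uniformly bounded. For the inverse we use
\[
y=(\eta-1)/\varepsilon_i,\qquad d\eta/d\eta'=(\eta/\eta')^3,\qquad1/\eta'\le\sqrt{4+2s}.
\]
These formulas show that the derivatives of $\psi_{i,n}^{-1}$ of each order are bounded by a constant times a power of $w'_{i,n}$.

Now let $g$ and $\bar g$ be compactly supported diffeomorphisms of $D$. Since $D$ is convex, the mean value theorem and the chain rule give
\begin{equation}\label{conj}
\big|\psi_{i,n}\,g\,\psi_{i,n}^{-1}-\psi_{i,n}\,\bar g\,\psi_{i,n}^{-1}\big|_r\le C\,(w'_{i,n})^{m(r)}\,|g-\bar g|_r .
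\end{equation}
Here the conjugates are extended by the identity, $m(r)$ depends only on $r$, and $C$ depends only on $r$ and on $C^r$ bounds for $g$ and $\bar g$. For $g\in G(J)$ put
\[
\Psi(g)_i=\id+\sum_{n\ge0}\big(\psi_{i,n}\,g_{i,n}\,\psi_{i,n}^{-1}-\id\big).
\]
The terms have disjoint supports. By \eqref{conj}, their $C^r$ norms are rapid on $J$, so the series converges in every $C^r$ norm. Thus $\Psi(g)_i$ is a smooth map, with smooth inverse $\Psi(g^{-1})_i$. Since $\varepsilon$ is rapid, we have $w_i\le Cw'_{i,n}$. So \eqref{conj} also shows that $\Psi(g)\in G(I)$ and that $\Psi$ is continuous. It is a homomorphism because the slabs are disjoint. Property (2) holds because $\tau_i^n=\Phi^{s_{i,n}}$ on $\sigma_{1,\varepsilon_i}Q$.
\end{proof}

\section{The vanishing theorem for families}
\label{sec6}

Let $X$ be a vector field supported in $Q$, and write $X_{a,b}=(\sigma_{a,b})_*X$.

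\begin{definition}
A \textit{squeezing} over a weighted set $I$ is a pair of families $a_i,b_i\in(0,1]$ such that the product $ab$ is rapid. Let $V(a,b)$ be the vector space of real families $t$ with $t=O((ab)^\infty)$. The associated \textit{squeezed flow} is the homomorphism
\[
e\colon V(a,b)\longrightarrow G(I),\qquad e(t)_i=\exp(t_iX_{a_i,b_i}).
\]
\end{definition}

For bounded $t_i$ and $\bar t_i$ we have $|e(t)_i-e(\bar t)_i|_r\le C_r(a_ib_i)^{-r}|t_i-\bar t_i|$. So $e$ is well defined and continuous.

\begin{theorem}\label{families}
For every $k\ge1$, every squeezed flow is $k$--trivial.
\end{theorem}

\begin{proof}
We use induction on $k$, for all $X$, $I$, $a$ and $b$ at once. By Theorem \ref{perfect}, the space $Z(G(I))$ is defined and simply connected, which gives the case $k=1$. Let $k\ge2$ and $v\in V(a,b)^k$. We regard $v$ as a family of vectors $v_i\in\R^k$.

\smallskip\noindent\textit{Step 1: Choice of the direction and the speed.}
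By \eqref{product}, we may treat the indices with $b_i\le a_i$ and those with $a_i<b_i$ separately. Exchanging $x$ and $y$ reduces the second case to the first, for another vector field. So assume that $b_i\le a_i$ for all $i$. Then $b\le\sqrt{ab}$ is rapid.

By Lemma \ref{scale}, there is a rapid family $\varepsilon$ with $0<\varepsilon_i\le1/8$ and $b=O(\varepsilon^\infty)$. Thus $b_i\le\varepsilon_i$ for almost all $i$. At the remaining indices we replace $b_i$ by $\varepsilon_i$. This does not change $V(a,b)$, and it changes $e$ only by conjugation with an element of the identity path component of $G(I)$. We may therefore assume that $b_i\le\varepsilon_i$ for all $i$.

\smallskip\noindent\textit{Step 2: A squeezed flow over $J$.}
Take $J$, $\Psi$ and $\tau$ from Section \ref{sec5}, and put
\[
a'_{i,n}=a_i\lambda_{i,n},\qquad b'_{i,n}=b_i/\varepsilon_i .
\]
These numbers lie in $(0,1]$. Since $b=O(\varepsilon^\infty)$, the bounds \eqref{bounds} give
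\[
a'_{i,n}b'_{i,n}\le C_m\,\varepsilon_i^{2m}(1+s_{i,n})^{-m}\le C_m\,(w'_{i,n})^{-m}
\]
for every $m$. So $(a',b')$ is a squeezing over $J$. Let $e'\colon V'=V(a',b')\to G(J)$ be the associated squeezed flow. It is $(k-1)$--trivial by the induction hypothesis, so Lemma \ref{torus} defines
\[
o(u)\in\pi_kZ(G(J)),\qquad u\in(V')^k .
\]

For $S\subset J$, let $1_Su$ be the family equal to $u$ on $S$ and to $0$ elsewhere. For a finite partition $J=\bigsqcup_lS_l$ we have
\begin{equation}\label{additive}
o(u)=\sum_lo(1_{S_l}u).
\end{equation}
Indeed, $\pi_kZ(G(J))=\bigoplus_l\pi_kZ(G(S_l))$ by \eqref{product}. By the uniqueness in Lemma \ref{torus}, $o(1_{S_l}u)$ has the same $l$--th component as $o(u)$, and its other components are zero.

The map $L_{i,n}$ carries $X_{a'_{i,n},b'_{i,n}}$ to $X_{a_i,b_i}$, which is supported in $\sigma_{1,\varepsilon_i}Q$. So Proposition \ref{assembly} gives
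\begin{equation}\label{formula}
\Psi(e'(t))_i=\prod_{n\ge0}\tau_i^n\exp(t_{i,n}X_{a_i,b_i})\,\tau_i^{-n},\qquad t\in V'.
\end{equation}

\smallskip\noindent\textit{Step 3: Shortening the periods.}
Using Lemma \ref{halve}, choose vectors $u_{i,n}\in\R^k$ and matrices $A_{i,n}\in\mathcal A$ with
\[
u_{i,0}=v_i,\qquad u_{i,n+1}=A_{i,n}u_{i,n},\qquad|u_{i,n}|\le2^{-n}|v_i| .
\]
By \eqref{bounds}, $a'_{i,n}b'_{i,n}\ge a_ib_ie^{-5\sqrt n}$. Therefore
\[
|u_{i,n}|\,(a'_{i,n}b'_{i,n})^{-m}\le|v_i|\,(a_ib_i)^{-m}\cdot2^{-n}e^{5m\sqrt n}
\]
is bounded for each $m$. Hence $u\in(V')^k$. The same holds for the shifted family $u^+_{i,n}=u_{i,n+1}$.

Partition $J$ into the finitely many sets $S_A=\{(i,n):A_{i,n}=A\}$, $A\in\mathcal A$. Then $1_{S_A}u^+=A(1_{S_A}u)$. By \eqref{additive} and Lemma \ref{torus}(2),
\[
o(u^+)=\sum_Ao\big(A(1_{S_A}u)\big)=\sum_Ao(1_{S_A}u)=o(u).
\]
Let $u^0$ be the part of $u$ with $n=0$. Applying \eqref{additive} once more, we obtain
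\begin{equation}\label{split}
o(u^+)=o(u^0)+o(u-u^0).
\end{equation}

\smallskip\noindent\textit{Step 4: Cancellation.}
Through $\Psi\circ e'$, the tuples $u^+$ and $u-u^0$ define two homomorphisms $\R^k\to G(I)$. By \eqref{formula}, conjugation by $\tau$ carries the first to the second. The two maps $T^k\to Z(G(I))$ are therefore homotopic. By the uniqueness in Lemma \ref{torus}, applied to $\Psi\circ e'$, we get
\[
\Psi_*o(u^+)=\Psi_*o(u-u^0).
\]
So \eqref{split} gives $\Psi_*o(u^0)=0$, and $(\Psi\circ e')_{u^0}$ is null-homotopic. By \eqref{formula}, this map is $e_v$.
\end{proof}

\begin{corollary}\label{euclid}
Let $X$ be a compactly supported vector field on $\R^q$, $q\ge2$, and let $\theta$ be a closed $1$--form on a closed manifold $N$. Then $\F(\theta,X)$ is concordant to the product structure.
\end{corollary}

\begin{proof}
After a dilation, $X$ is supported in $Q$. Apply Theorem \ref{families} with $I$ a point and $a=b=1$. It shows that the flow $\R\to\Diff_c(D)\subset\Diff_c(\R^q)$ is $k$--trivial for all $k$. The periods of $\theta$ generate a subgroup of $\R$ isomorphic to some $\Z^k$. So the classifying map $N\to\BB\R\simeq B\R^\delta$ factors through $T^k$ up to homotopy. Now use Theorem \ref{MT}(2).
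\end{proof}

\section{Flows on arbitrary manifolds}
\label{sec7}

A partition of unity splits a vector field into pieces which need not commute. Nevertheless, the pieces can be removed one at a time.

\begin{lemma}\label{local}
Let $X$ and $X'$ be compactly supported vector fields on $M$ which agree outside a compact subset of a chart $\R^q\subset M$, where $q\ge2$. Then $\F(\theta,X)$ and $\F(\theta,X')$ are concordant.
\end{lemma}

\begin{proof}
We may assume that $X=X'$ at all points $p$ of the chart with $|p|\ge1/2$. Choose $\chi\in C_c^\infty(\R^q)$ with $\chi(p)=1$ for $|p|\le3$. Consider the structures $\Hh=\F(\theta,\chi X)$ and $\Hh'=\F(\theta,\chi X')$ on $N\times\R^q$. By Corollary \ref{euclid} there is a concordance $\mathcal C$ between them. It is constant on $\{|p|\ge R\}$ for some $R$. We modify it so that it becomes constant on $\{|p|\ge2\}$.

Choose a smooth function $\beta\ge0$ supported in $(1,2)$ with $\beta(3/2)=R$, and put
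\[
\zeta_t(p)=p+t\,\beta(|p|)\,p/|p|,\qquad0\le t\le1 .
\]
The normal bundles of our structures are trivialized, so the structures can be pulled back by the smooth maps $\zeta_t$. The homotopy $\zeta_t$ gives concordances from $\Hh$ to $\zeta_1^*\Hh$ and from $\Hh'$ to $\zeta_1^*\Hh'$, both constant on $\{|p|\ge2\}$.

Since $|\zeta_1(p)|\ge|p|$, the structures $\zeta_1^*\Hh$ and $\zeta_1^*\Hh'$ agree on $\{|p|\ge1\}$. The concordance $\zeta_1^*\mathcal C$ between them is constant near the sphere $|p|=3/2$, because $|\zeta_1|>R$ there. Keep it inside this sphere, and replace it by the constant concordance outside.

Together these give a concordance from $\Hh$ to $\Hh'$ which is constant on $\{|p|\ge2\}$. On $\{|p|<3\}$ its ends are $\F(\theta,X)$ and $\F(\theta,X')$. We restrict it to this ball and extend it by the constant concordance over the rest of $M$.
\end{proof}

\begin{theorem}[Vanishing Theorem]\label{main}
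Let $\dim M\ge2$, and let $X$ be a compactly supported smooth vector field on $M$.
\begin{enumerate}
\item For every closed $1$--form $\theta$ on a closed manifold $N$, the structure $\F(\theta,X)$ is concordant to the product structure.
\item The map $B\R^\delta\to\BB\Diff_c(M)^+$ is null-homotopic on every finite subcomplex.
\item For all $k\ge1$, the homomorphisms from $H_k(\R^\delta;\Z)$ to $H_k(\BB\Diff_c(M);\Z)$ and to $H_k(\Diff_c(M)^\delta;\Z)$ are zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Replacing $M$ by a neighborhood of the support of $X$, we may assume that $M$ is closed or the interior of a compact manifold. Write $X=X_1+\dots+X_l$, with each $X_j$ compactly supported in a chart. Lemma \ref{local} applies to consecutive partial sums, and $\F(\theta,0)$ is the product structure. This proves (1).

Take $N=T^k$ and $\theta$ linear. By (1) and Theorem \ref{MT}(2), every map $T^k\to B\R^\delta$ becomes null-homotopic in $\BB\Diff_c(M)^+$. A map from a finite complex to $B\R^\delta$ factors through a torus up to homotopy, so (2) follows. Finally, every homology class is carried by a finite subcomplex, and the plus construction does not change homology. This proves (3).
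\end{proof}

\section{Concordance and cobordism of foliations}
\label{sec8}

The concordances of Theorem \ref{main} are Haefliger structures and may be singular. We now draw two conclusions about foliations.

\begin{corollary}\label{foliations}
Let $M$ and $N$ be closed manifolds, with $q=\dim M\ge2$. Let $X$ be a vector field on $M$, and let $\theta$ be a closed $1$--form on $N$.
\begin{enumerate}
\item There is a foliation of codimension $q$ on $N\times M\times[0,1]$, transverse to the boundary, which restricts to $\F(\theta,X)$ at one end and to the product foliation at the other.
\item If $N$ is an oriented boundary, for instance a torus, then $\F(\theta,X)$ extends to a foliated product on $W\times M$, for some compact oriented manifold $W$ with $\partial W=N$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We use Thurston's existence theorem \cite{Th2} in its relative form. Let $\Hh$ be a Haefliger structure of codimension at least two on a compact manifold $P$, which is a foliation near $\partial P$. Suppose that its differential near $\partial P$ extends to an epimorphism from $TP$ to the normal bundle. The theorem states that $P$ then has a foliation which agrees with $\Hh$ near $\partial P$.

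Apply this to the concordance of Theorem \ref{main}(1), taken to be constant near the ends. Its normal bundle is the pull-back of $TM$. For $\xi\in TN$ and $\xi'\in TM$, its differentials at the two ends are $\xi'-\theta(\xi)X$ and $\xi'$. Linear interpolation between them gives the required epimorphism.

(2) The map $\BB\Diff(M)\to\BB\Diff(M)^+$ is a homology isomorphism, and hence an isomorphism on oriented bordism. By Theorem \ref{main}(2), the classifying map of $\F(\theta,X)$ is bordant to a constant map on $N$. The latter is null-bordant.
\end{proof}

\begin{example}
Let $\mathrm{SU}(2)$ act smoothly on a closed manifold $M$ of dimension at least two. The inclusion of a maximal torus induces a surjection onto $H_2(\mathrm{SU}(2)^\delta;\Z)$ (cf.\ \cite{AD}). The map $H_2(\R^\delta;\Z)\to H_2((\R/\Z)^\delta;\Z)$ is also onto. So by Theorem \ref{main}(3), the homomorphism
\[
H_2(\mathrm{SU}(2)^\delta;\Z)\longrightarrow H_2(\Diff(M)^\delta;\Z)
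\]
is zero. For the action of $\mathrm{SU}(2)$ on itself and rational coefficients, this was proved by Nariman \cite{N}.
\end{example}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Our argument does not apply in dimension one. A second direction is used to close up the segments in Lemma \ref{commutators}, and again to produce the factor $\lambda_{i,n}$, which makes $a'b'$ decay rapidly in $n$.
\item The theorem has no area preserving analogue. If a compactly supported Hamiltonian flow on $\R^2$ has nonzero Calabi invariant, then a multiple of the Calabi homomorphism is a left inverse of the flow. So $H_*(\R^\delta;\Z)$ injects into the homology of the discrete group of compactly supported area preserving diffeomorphisms.
\end{enumerate}
\end{remarks}

\end{document}
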